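\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak g}\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}\newcommand{\fl}{\mathfrak l}
\newcommand{\fv}{\mathfrak v}\newcommand{\fu}{\mathfrak u}
\newcommand{\fk}{\mathfrak k}\newcommand{\fy}{\mathfrak y}
\newcommand{\fa}{\mathfrak a}\newcommand{\fr}{\mathfrak r}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\WF}{WF}\DeclareMathOperator{\AV}{AV}
\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
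\newcommand{\para}[1]{\refstepcounter{subsubsection}\par\bigskip
  \noindent\textbf{\thesubsubsection}\ \textit{#1.}\ }
\newtheorem*{thm}{Theorem}\newtheorem*{pro}{Proposition}
\newtheorem*{lem}{Lemma}\newtheorem*{cor}{Corollary}
\newtheorem*{fac}{Fact}\newtheorem*{defn}{Definition}
\renewcommand{\labelenumi}{\roman{enumi})}
\numberwithin{equation}{section}

\title{Wave front sets and unipotent periods\\ of real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be a Casselman--Wallach representation of a real reductive group,
and let $\psi$ be a unitary character of an arbitrary unipotent subgroup $N$.
We prove that $\pi$ has a non-zero continuous $(N,\psi)$-equivariant functional
exactly when the differential of $\psi$ extends to an element of the wave front
set of $\pi$. This settles a conjecture of Gourevitch and Sahi on degenerate
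Whittaker functionals. The proof also answers their question on the wave front
set of a Jacquet module.
\end{abstract}

\tableofcontents

\section{Main theorem}

Let $G$ be the group of real points of a connected reductive $\RR$-group
$\mathbf G$. We identify its Lie algebra $\g$ with $\g^*$ by an invariant
non-degenerate symmetric form $\la\ ,\ \ra$. By a \emph{representation} of $G$ we
mean a smooth admissible Fr\'echet representation of moderate growth and finite
length. Such a representation $\pi$ has a wave front set $\WF(\pi)\subset\g$,
which is a closed union of real nilpotent orbits, see \ref{characters}.

A \emph{datum} is a pair $(\n,\eta)$, where $\n$ is the Lie algebra of a
unipotent algebraic subgroup $N$ of $G$ and $\eta\in\n^*$ vanishes on $[\n,\n]$.
It defines the unitary character $\psi(\exp X)=e^{i\eta(X)}$ of $N$. We call
$\pi$ \emph{$(\n,\eta)$-distinguished} if it has a non-zero continuous linear
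form $\lambda$ such that $\lambda\circ\pi(n)=\psi(n)\lambda$ for all $n\in N$.
We put
$$A(\n,\eta):=\{\xi\in\g,\ \la\xi,X\ra=\eta(X)\hbox{ for all }X\in\n\}.$$

\begin{thm}
For every representation $\pi$ and every datum $(\n,\eta)$,
$$\pi\hbox{ is $(\n,\eta)$-distinguished}\iff
A(\n,\eta)\cap\WF(\pi)\neq\emptyset.$$
\end{thm}

The datum need not be homogeneous for any grading of $\g$. Note also that no
closure appears in the statement, although the image of $\WF(\pi)$ in $\n^*$ need
not be closed. For instance, the entries $(x_{21},x_{32},x_{31})$ of a nilpotent
$3\times3$ matrix of rank one can be $(1,1,\varepsilon)$ for any
$\varepsilon\ne0$, but not $(1,1,0)$.

We single out three consequences. Recall that a \emph{Whittaker pair} $(S,f)$
consists of an element $S\in[\g,\g]$ which is \emph{hyperbolic}, meaning that
$\ad S$ is diagonalizable over $\RR$, and of an element $f$ of the eigenspace
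$\g^S_{-2}$.

\begin{cor}
\begin{enumerate}
\item Let $(S,f)$ be a Whittaker pair, and $(\n,\eta)$ a datum with
$\n\supset\g^S_{\geq2}$ and $\eta=\la f,\cdot\ra|_{\n}$. Then $\pi$ is
$(\n,\eta)$-distinguished if and only if $f\in\WF(\pi)$.
\item Let $\tau$ be an irreducible unitary representation of a unipotent subgroup
$N$. There is a non-zero continuous $N$-map $\pi\to\tau^\infty$ if and only if
the Kirillov orbit of $\tau$ lies in the image of $\WF(\pi)$ in $\n^*$.
\item Let $G$ be quasi-split and $\pi$ generic. For every datum $(\n,\eta)$, some
conjugate of $\pi$ under $\mathbf G_{\rm ad}(\RR)$ is $(\n,\eta)$-distinguished.
\end{enumerate}
\end{cor}

Here is what was known. When $N$ is maximal and $\psi$ is trivial, the theorem is
Casselman's subrepresentation theorem. When $N$ is maximal and $\psi$ is
non-degenerate, it is due to Kostant \cite{Kos} and Matumoto \cite{Mat92}.
For other parabolic subgroups, Matumoto \cite{Mat87} gave a necessary condition
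in terms of complex orbits. Gourevitch and Sahi \cite[Thm B]{GS} treated all
characters of a maximal unipotent subgroup of a quasi-split group, up to the
action of a finite group of automorphisms. They removed this ambiguity for
${\rm GL}_n(\RR)$ and for complex groups, and conjectured that it can always be
removed. Point i) proves their conjecture.

Point i) covers, more generally, all the degenerate Whittaker models of Gomez,
Gourevitch and Sahi \cite{GGS1,GGS2}. In the $p$-adic case, such models go back
to M\oe glin and Waldspurger \cite{MW}. For the \emph{neutral} ones, which are
attached to $\mathfrak{sl}_2$-triples, see also Deng's recent comparison with
orbit closures in the local character expansion \cite{Deng}.

The problem for arbitrary $(N,\psi)$ was raised by Liu and Prasad \cite{LP}, over
finite and non-archimedean fields. They state a conjecture for generic
representations, and prove it for ${\rm GL}_n$ and for Steinberg
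representations. Point iii) is the archimedean form of their conjecture. The
theorem solves the archimedean problem for all groups and all representations.

\medskip

The proof has three steps. In section \ref{sec:jacquet} we show that the wave
front set of the Jacquet module of $\pi$, with Levi subgroup $L$, is
$\WF(\pi)\cap\fl$. This answers a question from the introduction of \cite{GS}.
In section \ref{sec:whittaker} we treat neutral models by an asymptotic analysis
of the character. Together, these results give the theorem for what we call
\emph{standard} data. In section \ref{sec:proof} we transform an arbitrary datum
into standard ones by a bounded number of Fourier expansions and root exchanges.

A Fourier expansion of a continuous functional is only a distribution in the new
frequency, and we cannot evaluate it at a point. For the necessity of our
condition, we therefore carry out the reduction on semialgebraic families of
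data. All frequencies are absorbed by conjugation at the end.

\section{Wave front sets and Jacquet modules}\label{sec:jacquet}

\subsection{Invariants of a representation}

\para{Conventions}\label{conventions}
We fix a Cartan involution $\theta$, which we may assume preserves
$\la\ ,\ \ra$, and put $K=G^\theta$. We write $U(\g)$ for the complex enveloping
algebra. We allow $\mathfrak{sl}_2$-triples $(e,h,f)$ to be zero. For such a
triple, $\g=[\g,f]\oplus\ker(\ad e)$. The Slodowy slice $f+\ker(\ad e)$ meets
every $G$-orbit whose closure contains $f$, and it meets the complex orbit of $f$
only at $f$.

Given a Whittaker pair $(S,f)$, put $a_R:=\exp(\frac12(\log R)S)$ for $R>0$. Then
$\Ad(a_R)$ acts on $\g^S_j$ by $R^{j/2}$. In particular,
\begin{equation}\label{contract}
\lim_{R\to\infty}R^{-1}\Ad(a_R)^{-1}\xi=f\quad\hbox{for all }\xi\in f+\g^S_{>-2}.
\end{equation}

We use the Casselman--Wallach equivalence between representations and
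Harish-Chandra modules \cite[Ch.~11]{Wal}. By the subrepresentation theorem, an
irreducible $\pi$ is the space of smooth vectors of a closed invariant subspace of
a principal series, realized in square integrable functions on $K$. Norms and
adjoints refer to this Hilbert space, on which $K$ acts unitarily. In the
principal series, $\pi(g)^*\pi(g)$ is multiplication by a smooth matrix function
of $(g,k)$. Compressing to the subspace, we see that
\begin{equation}\label{normsmooth}
g\mapsto\pi(g)^*\pi(g)\hbox{ is smooth for the operator norm.}
\end{equation}

\para{Characters}\label{characters}
Let $\pi$ be irreducible, with character $\Theta$ and Gelfand--Kirillov dimension
$d$. By definition $0\in\WF(\pi)$, and $\xi\neq0$ lies outside $\WF(\pi)$ if there
is $\chi\in C_c^\infty(\g)$, with small support and equal to $1$ near $0$, such that
$$\zeta\mapsto\Theta\big(\exp_*(\chi(X)e^{-i\la\zeta,X\ra}dX)\big)$$
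decreases rapidly in a conic neighbourhood of $\xi$. For a representation of
finite length, we take the union over all irreducible constituents.

For $\chi\in C_c^\infty(\g)$, put $\hat\chi(\xi)=\int\chi(X)e^{i\la\xi,X\ra}dX$.
Let $\chi^{[R]}$ be the image of $\chi(X)dX$ under $X\mapsto\exp(X/R)$. It is a
smooth measure on $G$ for large $R$.

\begin{fac}
\begin{enumerate}
\item {\rm(\cite{BV,Ros,SV})} There is a measure $\mu_\pi$, which is a linear
combination with positive coefficients of the invariant measures on some
nilpotent orbits of dimension $2d$, such that
$$\lim_{R\to\infty}R^{-d}\,\Theta(\chi^{[R]})=\int\hat\chi\,d\mu_\pi
\quad\hbox{for all }\chi\in C_c^\infty(\g).$$
This measure is tempered, and its support is $\WF(\pi)$.
\item {\rm(\cite[Thm 1.2]{Vog78})} Let $\Delta\geq0$ be the Laplacian of $K$.
The number of eigenvalues $\leq R^2$ of $\pi(\Delta)$, counted with multiplicity,
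is $O(R^d)$.
\end{enumerate}
\end{fac}

By the Banach--Steinhaus theorem, we may replace $\chi$ on the left side of i) by
a family $\chi_R$ with fixed compact support which converges to $\chi$ in
$C_c^\infty(\g)$. By ii), for large $n$ the trace norm of
$\pi(1+R^{-2}\Delta)^{-n}$ is $O(R^d)$. Hence
\begin{equation}\label{tracenorm}
\|\pi(\varphi)\|_1\leq CR^d\,\big\|\pi\big((1+R^{-2}\Delta)^n\varphi\big)\big\|
\end{equation}
for all $R\geq1$ and all compactly supported smooth measures $\varphi$. Here and
below, convolution is written as a product.

\para{Associated varieties}\label{assoc}
For a finitely generated $U(\g)$-module $M$, let $\AV(M)\subset\g_\CC$ be the
support of $\gr M$ for any good filtration.

\begin{fac}
Let $M$ be the Harish-Chandra module of $\pi$.
\begin{enumerate}
\item {\rm(\cite[Thm 8.4]{Vog91}, \cite{Gab})} If $\pi$ is irreducible, all
components of $\AV(M)$ have dimension $d$. The variety of the annihilator of $M$
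is a union of complex nilpotent orbits, and has dimension $2d$.
\item {\rm(\cite{SV,BS})} A real nilpotent orbit lies in $\WF(\pi)$ if and only if
its Kostant--Sekiguchi transform lies in $\AV(M)$.
\end{enumerate}
\end{fac}

\subsection{Jacquet modules}

\para{Statement}\label{jacquet}
Let $LV$ be a parabolic subgroup with unipotent radical $V$. After conjugation, we
may assume that $L$ is $\theta$-stable. Let $M$ be the Harish-Chandra module of
$\pi$. Then $M_V:=M/\fv M$ is a Harish-Chandra module for $L$, and we denote its
globalization by $\pi_V$. Frobenius reciprocity and the Casselman--Wallach theorem
provide a continuous $L$-map $\pi\to\pi_V$, which is $V$-invariant and has dense
image.

\begin{thm}
We have $\WF(\pi_V)=\WF(\pi)\cap\fl$.
\end{thm}

A nilpotent element of $\fl$ is $L$-conjugate to a member of a Cayley triple in
$\fl$. The Cayley transform of this triple computes the Kostant--Sekiguchi
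correspondence for both $L$ and $G$. By Fact \ref{assoc} ii), it thus suffices to
prove that
\begin{equation}\label{AVjac}
\AV(M_V)=\AV(M)\cap\fl_\CC.
\end{equation}

Choose a finite dimensional $K$-stable subspace $E$ which generates $M$. Since
$\g=\fl+\fv+\fk$, the filtration $U_n(\g)E$ equals $U_n(\fl+\fv)E$. It therefore
induces a good filtration on $M_V$, and $\gr M_V$ is a quotient of
$\gr M/\fv\gr M$. The latter is supported in
$\AV(M)\cap(\fk+\fv)_\CC^\perp$, and $(\fk+\fv)^\perp\subset\fl$. This gives the
inclusion $\subset$ in (\ref{AVjac}).

For the other inclusion we degenerate $M$ along the center of $L$. This idea comes
from \cite{ENV}, and it is used for Borel subgroups in \cite{GS}, in the language
of $D$-modules. We work directly with filtered modules.

\para{A degeneration}\label{degen}
Choose a hyperbolic $z$ with integral eigenvalues such that $\theta z=-z$,
$\fl=\g^z_0$ and $\fv=\g^z_{>0}$. Put $\fv^-=\theta\fv$. Let $U(\g)[s]$ act on
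$M[s,s^{-1}]$ by
$$X\star x:=s^{-j}Xx\quad\hbox{for }X\in\g^z_j.$$
Let $\cM$ be the submodule generated by $E$, and put $M_0:=\cM/s\cM$. We have
$\cM[s^{-1}]=M[s,s^{-1}]$. For $X\in\g^z_j$ with $j>0$,
\begin{equation}\label{ks}
(\theta X+s^{2j}X)\star E=s^j(\theta X+X)E\subset s^jE.
\end{equation}

\begin{lem}
We have $\AV(M_0)\cap\fl_\CC\subset\AV(M_V)$.
\end{lem}
\begin{proof}
Since $M=U(\fv)U(\fl)E$, we have $M\subset\cM$ and $\fv M\subset s\cM$. We get an
$\fl$-map $M_V\to M_0$, whose image $W$ is generated over $U(\fl)$ by the image of
$E$. By (\ref{ks}), $W$ is killed by $\fv^-$. Hence $M_0$ is a quotient of
$U(\g)\otimes_{U(\fl+\fv^-)}W$. Every point of the associated variety of this
induced module restricts on $\fl$ to a point of $\AV(W)\subset\AV(M_V)$.
\end{proof}

\para{The special fiber}
The next lemma completes the proof of (\ref{AVjac}).

\begin{lem}
We have $\AV(M)\cap\fl_\CC\subset\AV(M_0)$.
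\end{lem}
\begin{proof}
Let $\xi\in\AV(M')\cap\fl_\CC$, where $M'=M_2/M_1$ is an irreducible subquotient of
$M$, of Gelfand--Kirillov dimension $d$. Put
$$\cM':=(\cM\cap M_2[s,s^{-1}])/(\cM\cap M_1[s,s^{-1}]).$$
This is a finitely generated $U(\g)[s]$-module without $s$-torsion, and
$\cM'/s\cM'$ is a subquotient of $M_0$. Filter $U(\g)[s]$ with $s$ in degree $0$,
and choose a good filtration of $\cM'$. Let $\Ch\subset\g_\CC\times\CC$ be the
support of $\gr\cM'$, and $\Ch_0$ its fiber at $s=0$.

We first show that $\dim\Ch_0\leq d$. The annihilator of $M'$ is stable under
$\ad z$, so it kills $\cM'$. Thus $\Ch_0$ lies in a union of nilpotent orbits of
dimension at most $2d$. By (\ref{ks}), the symbols of the elements
$\theta X+s^{2j}X$ kill $\gr\cM$, for the filtration generated by $E$. So do the
elements of $\fk\cap\fl$. Hence $\Ch_0\subset\fr_\CC^\perp$, where
$\fr=(\fk\cap\fl)+\fv^-$.

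Now $(K\cap L)_\CC V^-_\CC$ has finitely many orbits on the flag variety $\rm Fl$
of $\g_\CC$. This follows from the Bruhat decomposition, since $(K\cap L)_\CC$ has
finitely many orbits on the flag variety of $\fl_\CC$. The preimage of
$\fr_\CC^\perp$ in $T^*{\rm Fl}$ is the union of the conormal bundles of these
orbits, so it has dimension $\dim{\rm Fl}$. The Springer fibers over a complex
nilpotent orbit $\cO$ have dimension $\dim{\rm Fl}-\frac12\dim\cO$. Therefore
$\dim(\cO\cap\fr_\CC^\perp)\leq\frac12\dim\cO$, which gives our bound.

Over $s\neq0$, the variety $\Ch$ is the image of $\AV(M')\times\CC^\times$ under an
automorphism which fixes $\fl_\CC\times\CC^\times$ pointwise. By Fact \ref{assoc}
i), the point $(\xi,0)$ thus lies on a component of $\Ch$ of dimension $d+1$. So it
lies on a $d$-dimensional component $Z$ of $\Ch_0$.

The localization of $\gr\cM'$ at the generic point of $Z$ has dimension one, and
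$s$ is a parameter for it. Hence the difference of lengths
$$\ell_Z\big({\rm coker}(s|\gr\cM')\big)-\ell_Z\big(\ker(s|\gr\cM')\big)$$
is a Hilbert--Samuel multiplicity, and is positive. The spectral sequence of the
filtered complex $\cM'\xrightarrow{s}\cM'$ starts from this kernel and cokernel.
Since the filtration is good, it reaches $\gr(\cM'/s\cM')$ after finitely many
pages. The difference of lengths is the same on all pages. It follows that
$Z\subset\AV(\cM'/s\cM')\subset\AV(M_0)$.
\end{proof}

\section{Whittaker pairs}\label{sec:whittaker}

In this section we test the character against measures which concentrate at the
identity as a parameter $R$ tends to infinity. This is in the spirit of Howe
\cite{Howe} and of Nelson and Venkatesh \cite{NV}, but our representations need
not be unitary. All families are defined for sufficiently large $R$.

\subsection{A necessary condition}

\para{Microlocal smallness}\label{small}
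Fix $f\in\g$ and $\frac12<\delta<1$. Let $\cB$ be the space of families of measures
$$\varphi_R=\exp_*\big(R^{\delta\dim\g}\chi_R(R^\delta X)\,e^{-iR\la f,X\ra}dX\big),$$
with $\chi_R$ bounded in $C_c^\infty(\g)$. It is stable under the involution
$\varphi^*(g)=\overline{\varphi(g^{-1})}$, under multiplication by $R^\delta$ times
a linear coordinate on $\g$, and under left convolution by $R^{-1}Y$ for $Y\in\g$.
It is also stable under convolution. Indeed, in the variables $R^\delta X$, the
non-linear terms of the Campbell--Hausdorff formula contribute $O(R^{1-2\delta})$
to the phase and to all its derivatives.

\begin{lem}
Let $\pi$ be irreducible and $f\notin\WF(\pi)$. Then
$\|\pi(u\varphi_R)\|=O(R^{-\infty})$ for all $\varphi\in\cB$ and $u\in U(\g)$.
\end{lem}
\begin{proof}
By Fourier inversion, $\varphi_R$ is a superposition of waves of frequencies
$Rf+R^\delta\omega$. The weights are $R^{\delta\dim\g}$ times a bounded family of
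Schwartz functions of $\omega$. Since $\delta<1$, the definition of $\WF(\pi)$
gives $\Theta(\varphi_R)=O(R^{-\infty})$.

By (\ref{tracenorm}) we have $\|\pi(\varphi_R)\|_1=O(R^d)$. Suppose that the
Hilbert--Schmidt norm $\|\pi(\varphi_R)\|_2$ is $O(R^c)$ for all $\varphi\in\cB$.
Write $\pi(g)^*=(\pi(g)^*\pi(g))\,\pi(g^{-1})$ and expand the first factor at
$g=1$, using (\ref{normsmooth}). For any $n\geq1$ we get, in operator norm,
$$\pi(\varphi_R)^*=\pi(\varphi_R^*)+\sum_{0<|\alpha|<n}R^{-\delta|\alpha|}\,
B_\alpha\,\pi(\varphi_{\alpha,R})+O(R^{-n\delta}),$$
with bounded operators $B_\alpha$ and families $\varphi_\alpha\in\cB$. Multiplying
by $\pi(\varphi_R)$ and taking the trace, we find
$$\|\pi(\varphi_R)\|_2^2=\Theta(\varphi_R^*\varphi_R)+O(R^{2c-\delta})+O(R^{d-n\delta}).$$
So we may replace $c$ by $c-\delta/2$. Iterating proves the lemma for $u=1$. The
general case follows, since $R^{-\deg u}u\varphi\in\cB$.
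\end{proof}

\para{An approximate identity}\label{necessary}
The next argument is an archimedean substitute for the approximation of unipotent
subgroups by compact open subgroups, due to Rodier and used in \cite{MW}.

\begin{pro}
Let $(S,f)$ be a Whittaker pair. If $\pi$ is
$(\g^S_{\geq2},\la f,\cdot\ra)$-distinguished, then $f\in\WF(\pi)$.
\end{pro}
\begin{proof}
A non-zero equivariant functional $\lambda$ induces one on some irreducible
subquotient, so we may assume that $\pi$ is irreducible. Suppose that
$f\notin\WF(\pi)$. Choose $\delta\in(\frac12,1)$ such that $2\delta$ exceeds all
eigenvalues $<2$ of $\ad S$. Take $\varphi\in\cB$ with $\chi_R=\chi$ fixed and
$\int\chi=1$. The operators $\pi(a_R)^{\pm1}$ and $\Ad(a_R)^{\pm1}$ have norms
bounded by a power of $R$. Hence Lemma \ref{small} gives, for all $v\in\pi$,
$$\lim_{R\to\infty}\lambda\big(\pi(a_R)\pi(\varphi_R)\pi(a_R)^{-1}v\big)=0.$$
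On the other hand, for $X=O(R^{-\delta})$ write $\exp X=\exp Y\exp Y'$, with
$Y\in\g^S_{\geq2}$, $Y'\in\g^S_{<2}$ and $Y+Y'=X+O(R^{-2\delta})$. Then
$\Ad(a_R)Y'\to0$ and $\la f,\Ad(a_R)Y\ra=R\la f,X\ra+o(1)$. Therefore
$$\lambda\big(\pi(a_R\exp(X)a_R^{-1})v\big)=e^{iR\la f,X\ra}\big(\lambda(v)+o(1)\big),$$
uniformly in $X$. The above limit is thus $\lambda(v)$, a contradiction.
\end{proof}

\subsection{Construction of functionals}

\para{Statement and notation}\label{neutral}
Fix a triple $(e,h,f)$, and write $\g_j=\g^h_j$. The alternating form
$\la f,[\cdot,\cdot]\ra$ is non-degenerate on $\g_1$. Let $\fy\subset\g_1$ be an
isotropic subspace, and put $\m=\fy\oplus\g_{\geq2}$.

\begin{pro}
If $f\in\WF(\pi)$, then $\pi$ is $(\m,\la f,\cdot\ra)$-distinguished.
\end{pro}

The proof occupies this subsection. We will integrate matrix coefficients over
$\exp\m$, after applying an element of $U(\g)$ which makes them integrable.

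We may assume that $f\neq0$. Put $\fu=\g_{\geq1}$ and $U=\exp\fu$. Choose an
irreducible constituent $\sigma$ of $\pi$ such that $f\in\WF(\sigma)$, and let
$\Theta$ and $d$ refer to $\sigma$. By moderate growth, there is an integer $b\geq0$
such that, for $X\in\fu$,
$$\|\sigma(\exp X)\|\leq C(1+|X|)^b\quad\hbox{and}\quad
|v'(\pi(\exp X)v)|\leq(1+|X|)^b\,\nu(v)\nu'(v').$$
Here $\nu$ and $\nu'$ are continuous seminorms on $\pi$ and on its contragredient
$\pi^\vee$.

We grade the real polynomial functions on $U$ by giving degree $j$ to the linear
coordinates on $\g_j$. Let $\cP_t$ be the space of polynomials of degree at most
$t$, on which $U$ acts by left translations. If $p\in\cP_t$ and $p(1)=0$, then
\begin{equation}\label{coprod}
p(ux)=p(u)+p(x)+\sum_ap'_a(u)p''_a(x),
\end{equation}
where $p'_a,p''_a\in\cP_{t-1}$ vanish at $1$. Put $r=\dim U+1$. Fix $q$ such that
$\cP_q$ contains all monomials of ordinary degree at most $b+r$. Let $\rho(u)$ be
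the maximum of $|p(u)|$, for $p$ in a basis of $\{p\in\cP_q,\ p(1)=0\}$. Then, for
some $c>0$,
\begin{equation}\label{rho}
\rho(\exp X)\geq c\max(|X|,|X|^{b+r}).
\end{equation}

\para{An invariant polynomial}\label{invariant}

\begin{lem}
There are an integer $k$ and a $U$-equivariant linear map $\gamma$, from $\cP_q$ to
the real homogeneous polynomials of degree $k$ on $\g$, such that $\gamma(1)$ takes
the value $1$ on $f+\g_{\geq0}$.
\end{lem}
\begin{proof}
Let $\mathbf P^-$ be the parabolic subgroup with Lie algebra $\g_{\leq0}$. The
exterior product of a basis of $\fu$ defines a $U$-invariant section of the
anticanonical bundle of $\mathbf G/\mathbf P^-$. This section is invertible exactly
on the big cell, which we identify with $U$. If $w_0$ is a sufficiently high power
of it, then $pw_0$ extends to a global section for every $p\in\cP_q$.

Let $W$ be the space of global sections of the corresponding power of the bundle.
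It is a finite dimensional real representation of $G$. If $k$ is the $h$-weight of
$w_0$ and $p$ is homogeneous, then $pw_0$ has weight $k-\deg p$. So $w_0$ spans the
highest $h$-eigenspace of $W$, and $f^kw_0$ spans the lowest one. Let $w_0^*$ be the
linear form which is $1$ on $f^kw_0$ and kills the other eigenspaces. It is
$U$-invariant. The formula $\gamma(p)(\xi):=w_0^*(\xi^k\cdot pw_0)$ defines the
required map.
\end{proof}

Let $\Gamma(p)\in U(\g)$ be $(iR)^{-k}$ times the symmetrization of $\gamma(p)$, and
put $D:=\Gamma(1)$. Then $D$ commutes with the Dirac measures $\delta_u$ for
$u\in U$. By equivariance, (\ref{coprod}) becomes
\begin{equation}\label{key}
p(u)\,\delta_uD=\Gamma(p)\delta_u-\delta_u\Gamma(p)
-\sum_ap'_a(u)\,\delta_u\Gamma(p''_a).
\end{equation}

\para{Two estimates}\label{estimates}
Let $\cA$ be the space of families $\chi_R^{[R]}$, with $\chi_R$ bounded in
$C_c^\infty(\g)$. Let $\cD$ be the complex algebra generated by $R^{-1}$ and
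$R^{-1}\g$. It contains all the $\Gamma(p)$. The space $\cA$ is a $\cD$-bimodule,
and it is stable under the adjoint action of $\g$. Hence
\begin{equation}\label{commut}
[\cD,\cD]\subset R^{-1}\cD\quad\hbox{and}\quad[\cD,\cA]\subset R^{-1}\cA.
\end{equation}
For $T\in\cA$ and $u\in U$, put $F_T(u):=R^{-d}\,\Theta(\delta_uT)$. Let $\cF_j$ be
the space of families $F_T$ with $T\in\cA D^j$.

\begin{lem}
Let $j\geq r(q+1)$.
\begin{enumerate}
\item For fixed $R$, there are continuous seminorms $\nu_1,\nu_1'$ such that
$$|v'(\pi(D^j\delta_{\exp X})v)|\leq(1+|X|)^{-r}\nu_1(v)\nu_1'(v')
\quad\hbox{for all }X\in\fu.$$
The same holds for $\sigma$.
\item For $F\in\cF_j$ we have $|F(\exp X)|\leq C(1+R|X|)^{-r}$, with $C$ independent
of $R$ and of $X\in\fu$.
\end{enumerate}
\end{lem}
\begin{proof}
Throughout, $p\in\cP_t$ vanishes at $1$, and $1\leq t\leq q$.

i) Multiply (\ref{key}) on the left by $D^{t-1}$. By induction on $t$, the element
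$p(u)D^t\delta_u$ is a finite sum of terms $P\delta_uQ$, with $P,Q\in U(\g)$
independent of $u$. So $\rho(\exp X)$ times our matrix coefficient is bounded by
$(1+|X|)^b$ times a product of seminorms. We conclude by (\ref{rho}).

ii) By (\ref{tracenorm}), every $F\in\cF_0$ satisfies
\begin{equation}\label{trivial}
|F(\exp X)|\leq C(1+|X|)^b.
\end{equation}
For $n\geq1$, put $\cG_n:=\sum_{l=1}^nR^{-l}\cF_{n-l}$. Both $\cF_n$ and $\cG_n$
decrease with $n$. We claim that
\begin{equation}\label{gain}
p\,\cF_{n+t}\subset\cG_n.
\end{equation}
Take $T\in\cA D^{n+t-1}$. Multiply (\ref{key}) on the right by $T$ and apply
$\Theta$. Since $\Theta$ is a trace and $D$ commutes with $\delta_u$, we get
$$p\,F_{TD}=F_{[T,\Gamma(p)]}-\sum_ap'_a\,F_{\Gamma(p''_a)T}.$$
The first term on the right lies in $\cG_{n+t-1}$, by (\ref{commut}) and the formula
$[D^m,\Gamma]=\sum_{l\geq1}\binom ml(\ad D)^l(\Gamma)D^{m-l}$. The other terms lie
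in $\cG_n$ by induction on $t$. This proves (\ref{gain}).

Next we show, by induction on $m\geq1$, that every $F\in\cF_{m(q+1)}$ satisfies
$$|F(u)|\leq C(1+|\log u|)^b\,R^{-m}\max\big(\rho(u)^{-1},\rho(u)^{-m}\big).$$
Apply (\ref{gain}) with $t=q$ and $n=(m-1)(q+1)+1$. For the terms in
$R^{-l}\cF_{n-l}$ with $l\geq m$, use (\ref{trivial}). If $l<m$, then
$n-l\geq(m-l)(q+1)$ and the induction hypothesis applies. We obtain
$$\rho(u)|F(u)|\leq C(1+|\log u|)^bR^{-m}\max\big(1,\rho(u)^{1-m}\big),$$
as required. Taking $m=r$ and using (\ref{rho}), we get
$|F(\exp X)|\leq C(R|X|)^{-r}$. For $R|X|\leq1$ we use (\ref{trivial}).
\end{proof}

\para{Non-vanishing}
We now prove Proposition \ref{neutral}. Let $\cO$ be an orbit which occurs in
$\mu_\sigma$ and whose closure contains $f$. Choose $\xi_0\in\cO$ in the Slodowy
slice at $f$. Then $\xi_0\in f+\g_{\geq0}$, so $\xi_0$ and $f$ have the same image
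$\eta$ in $\m^*$, and $\gamma(1)(\xi_0)=1$. Since $\ad f$ is injective on $\fu$, so is
$\ad\xi_0$, as one sees on components of lowest degree. Equivalently, the
projection $\cO\to\fu^*$ is a submersion at $\xi_0$. Hence so is $\cO\to\m^*$.

Put $j=2r(q+1)$. Choose $\chi\in C_c^\infty(\g)$ with $\hat\chi\geq0$ and
$\hat\chi(\xi_0)>0$, and let $F=F_T$ for $T=\chi^{[R]}D^j$. For fixed $X\in\m$, the
measure $\delta_{\exp(X/R)}T$ has the form $\chi_R^{[R]}$, where $\chi_R$ converges in
$C_c^\infty(\g)$. The Fourier transform of its limit is
$e^{i\la\cdot,X\ra}\gamma(1)^j\hat\chi$. By Fact \ref{characters} i),
$$F(\exp(X/R))\longrightarrow
F_\infty(X):=\int e^{i\la\xi,X\ra}\,\gamma(1)(\xi)^j\,\hat\chi(\xi)\,d\mu_\sigma(\xi).$$
By Lemma \ref{estimates} ii), this convergence is dominated by $C(1+|X|)^{-r}$. So
$F_\infty$ is integrable on $\m$, and
\begin{equation}\label{limit}
R^{\dim\m}\int_\m F(\exp X)e^{-iR\eta(X)}dX\longrightarrow
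\int_\m F_\infty(X)e^{-i\eta(X)}dX.
\end{equation}

Now $F_\infty$ is the Fourier transform of the image on $\m^*$ of the finite positive
measure $\gamma(1)^j\hat\chi\,\mu_\sigma$. This image therefore has a continuous
density, and the limit in (\ref{limit}) is a positive multiple of its value at
$\eta$. Because of the submersion at $\xi_0$, the image dominates a positive
multiple of Lebesgue measure near $\eta$. Hence the limit is positive.

Fix $R$ such that the left side of (\ref{limit}) is non-zero. The smoothing
operator $\sigma(\chi^{[R]})$ is an absolutely convergent sum of tensors
$v\otimes v'$ in $\sigma\widehat\otimes\sigma^\vee$. By Lemma \ref{estimates} i) we
may integrate this sum term by term. We find $v$ and $v'$ such that
$$\int_\m v'\big(\sigma(D^j\delta_{\exp X})v\big)\,e^{-iR\eta(X)}dX\neq0.$$
Matrix coefficients of $\sigma$ are matrix coefficients of $\pi$, so the same holds
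for some $v\in\pi$ and $v'\in\pi^\vee$. With $v'$ fixed, this integral is a non-zero
continuous functional of $v\in\pi$, equivariant for $(\m,R\eta)$. Finally, the
element $a_R$ attached to $h$ normalizes $\m$, and conjugates the data $(\m,R\eta)$
and $(\m,\eta)$. This proves the proposition.

\subsection{Standard data}

\para{The theorem in the standard case}\label{standard}

\begin{defn}
A datum is \emph{standard} if it has the form
$$\n=\fv\oplus\fl^h_{\geq2}\oplus\fy,\qquad\eta=\la f,\cdot\ra|_\n,$$
where $\fl=\g^z_0$ and $\fv=\g^z_{>0}$ for some hyperbolic $z$, where $(e,h,f)$ is a
triple in $\fl$, and where $\fy\subset\fl^h_1$ is isotropic.
\end{defn}

Put $S=h+tz$ with $t$ large. Then $(S,f)$ is a Whittaker pair, and
\begin{equation}\label{larget}
\g^S_{\geq2}=\fv\oplus\fl^h_{\geq2},\qquad\g^S_{>0}=\fv\oplus\fl^h_{\geq1}.
\end{equation}

\begin{pro}
The main theorem holds for standard data.
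\end{pro}
\begin{proof}
If $\pi$ is distinguished, then $f\in A(\n,\eta)\cap\WF(\pi)$ by Proposition
\ref{necessary}. Conversely, suppose that $A(\n,\eta)$ meets $\WF(\pi)$. Since
$A(\n,\eta)\subset f+\g^S_{>-2}$, formula (\ref{contract}) gives $f\in\WF(\pi)$. By
Theorem \ref{jacquet} we get $f\in\WF(\pi_V)$. Proposition \ref{neutral}, applied to
$L$, provides a non-zero functional on $\pi_V$ which is equivariant for
$\fl^h_{\geq2}\oplus\fy$. We compose it with $\pi\to\pi_V$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Reduction to standard data}

\para{Moves}\label{moves}
A \emph{move} for a datum $(\n,\eta)$ is a nilpotent element $X\notin\n$ of
$[\g,\g]$ such that
$$[X,\n]\subset\n\quad\hbox{and}\quad\eta([X,[X,\n]])=0.$$
Then $\n+\RR X$ is the Lie algebra of a unipotent group. The subspace
$$\n_X:=\{Y\in\n,\ \eta([X,Y])=0\}$$
contains $[\n,\n]$ and $[X,\n]$. So $\n':=\n_X\oplus\RR X$ is a subalgebra. For
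$c\in\RR$, let $\eta_c$ be the form on $\n'$ which agrees with $\eta$ on $\n_X$ and
sends $X$ to $c$. The pairs $(\n',\eta_c)$ are data, which we call the
\emph{successors} of $(\n,\eta)$. The move is an \emph{expansion} if $\n_X=\n$, and an
\emph{exchange} otherwise. The second case is the root exchange of Ginzburg, Rallis
and Soudry \cite{GRS}, see also \cite{GGS1}.

\begin{lem}
\begin{enumerate}
\item We have $A(\n,\eta)\subset\bigcup_cA(\n',\eta_c)\subset\Ad(G)A(\n,\eta)$.
\item If $\pi$ is $(\n',\eta_c)$-distinguished for some $c$, then it is
$(\n,\eta)$-distinguished.
\end{enumerate}
\end{lem}
\begin{proof}
Everything is clear for an expansion, and so is the first inclusion for an
exchange. In the case of an exchange, write $\n=\n_X\oplus\RR Y$ with
$\eta([X,Y])=1$. For $\xi\in A(\n',\eta_c)$ and $Z\in\n$, we have
$$\la\Ad(\exp tX)\xi,Z\ra=\la\xi,Z\ra-t\,\eta([X,Z]).$$
A suitable $t$ therefore brings $\xi$ into $A(\n,\eta)$. This proves i).

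Let $\lambda'\neq0$ be equivariant for $(\n',\eta_c)$, and put
$W_v(t)=\lambda'(\pi(\exp tY)v)$. The element $\Ad(\exp tY)X$ lies in $\n'$, and
$\eta_c$ takes the value $c-t$ on it. Hence
$$W_{\pi(X)v}(t)=i(c-t)W_v(t),\qquad W_{\pi(\exp xX)v}(t)=e^{ix(c-t)}W_v(t).$$
By moderate growth, the $W_v$ have polynomial growth of an order independent of
$v$. The first formula then shows that they decrease rapidly, continuously in $v$.
So $\lambda(v):=\int W_v(t)e^{-it\eta(Y)}dt$ is a continuous functional, and it is
equivariant for $(\n,\eta)$. If it were zero, the second formula would force the
Fourier transform of every $W_v$ to vanish, and $\lambda'$ would be zero.
\end{proof}

\para{The reduction}\label{reduction}
Let $\cW_0$ be the set of standard data. Let $\cW_{k+1}$ consist of $\cW_k$ and of the
data which admit a move all of whose successors lie in $\cW_k$. These sets are stable
under conjugation by $G$.

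\begin{pro}
For $k$ large enough, $\cW_k$ is the set of all data.
\end{pro}

The proof uses the deformation $h+tz$ of Gomez, Gourevitch and Sahi
\cite{GGS1,GGS2}, see also \cite{GGKPS}. These authors deform the unipotent group
attached to a Whittaker pair. We only keep track of a lower and an upper bound for
$\n$, which allows us to start from an arbitrary datum.

\begin{proof}
Call $(\n,\eta)$ \emph{adapted} to a Whittaker pair $(S,f)$ if
$$\g^S_{\geq2}\subset\n\subset\g^S_{>0}\quad\hbox{and}\quad
\eta=\la f,\cdot\ra\hbox{ on }\g^S_{\geq2}.$$
Every $\n$ lies in $\g^S_{>0}$ for some hyperbolic $S$. Scaling $S$ down makes
$\g^S_{\geq2}$ zero, so every datum is adapted to a pair $(S,0)$. It therefore
suffices to prove the following claim.

\smallskip
\emph{Let a datum be adapted to $(S,f)$. Using conjugations and at most
$2(\dim\g)^2$ moves, and whichever successors are taken, we can reach either a
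standard datum, or a datum adapted to a pair $(S',f')$ such that
$\dim\Ad(G)f'>\dim\Ad(G)f$.}
\smallskip

By the graded Jacobson--Morozov theorem, there is a triple $(e,h,f)$ with
$h\in\g^S_0$ and $e\in\g^S_2$. Then $z:=S-h$ is hyperbolic and centralizes the
triple. Put $S_t=h+tz$ for $t\geq1$. Call $t$ \emph{critical} if $\ad S_t$ has the
eigenvalue $0$ or $2$ on $\g^z_{<0}\oplus\g^z_{>0}$. There are at most $2\dim\g$
critical values. If $(t,t']$ contains no critical value, then
$\g^{S_{t'}}_{\geq2}\subset\g^{S_t}_{\geq2}$ and
$\g^{S_t}_{>0}\subset\g^{S_{t'}}_{>0}$. So a datum adapted to $(S_t,f)$ is also
adapted to $(S_{t'},f)$.

Suppose now that our datum is adapted to $(S_t,f)$ for $t$ slightly smaller than a
critical value $t_0>1$. Write $\g_j$ for the eigenspaces of $\ad S_{t_0}$, and
decompose $\g_j=\g_j^-\oplus\g_j^0\oplus\g_j^+$ according to the sign of $\ad z$.
Our assumption reads
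$$\fa:=\g_2^-\oplus\g_2^0\oplus\g_{>2}\ \subset\ \n\ \subset\ \fu:=\g_0^-\oplus\g_{>0},
\qquad\eta=\la f,\cdot\ra\hbox{ on }\fa.$$
Both $\fa$ and $\g_{\geq2}$ are ideals of the nilpotent algebra $\fu$. Choose ideals
$\fa=\fa_0\subset\dots\subset\fa_m=\g_{\geq2}$, each of codimension one in the next,
such that $[\fu,\fa_{l+1}]\subset\fa_l$.

Suppose that $\fa_l\subset\n$ and that $X\in\fa_{l+1}$ is not in $\n$. Then $X$
normalizes $\n$. Moreover $[X,[X,\n]]$ and $[X,\fa_l]$ lie in $\g_{\geq4}$, where
$\eta$ vanishes. So $X$ is a move, and its successors satisfy
$\fa_{l+1}\subset\n'\subset\fu$, with the same character on $\fa_l$. After at most
$\dim\g$ moves, we reach a datum such that
$$\g_{\geq2}\subset\n\subset\fu,\qquad\eta=\la f+f_1,\cdot\ra\hbox{ on }\g_{\geq2},
\qquad f_1\in\g_{-2}^-.$$

This datum is adapted to $(S_{t_0},f+f_1)$. Indeed, let $Y\in\n$ have component $Y_0$
in $\g_0^-$. The relation $\eta([Y,\g_2])=0$ gives $[Y_0,f+f_1]=0$. So the component
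of $Y_0$ of highest $z$-weight commutes with $f$. But the $h$-weights of $\g_0^-$ are
positive, so $\ad f$ is injective there. Hence $Y_0=0$.

The group $\exp\g_0^-$ centralizes $S_{t_0}$, and we have
$\g_{-2}^-=[\g_0^-,f]\oplus(\g_{-2}^-\cap\ker\ad e)$. Conjugating the datum by this
group, one $z$-weight at a time in decreasing order, we arrange that $[e,f_1]=0$.
If $f_1\neq0$, then $f':=f+f_1$ is a point of the Slodowy slice other than $f$. So it
is not in the complex orbit of $f$, while $\Ad(\exp xz)f'\to f$ as $x\to+\infty$.
Its orbit thus has larger dimension, and the claim holds. If $f_1=0$, the datum is
adapted to $(S_{t_0},f)$, and we go on to the next critical value.

There remains the case where we pass all critical values. By (\ref{larget}), we then
have $\n=\fv\oplus\fl^h_{\geq2}\oplus\fy$ for some $\fy\subset\fl_1^h$, and
$\eta=\la f,\cdot\ra$ on the first two summands. Since $\eta$ is a character, $\fy$ is
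isotropic. Conjugation by $\exp Y$, for $Y\in\fl^h_1$, preserves $\n$ and changes
$\eta$ only on $\fy$, where it subtracts $\la f,[Y,\cdot]\ra$. By non-degeneracy, we
can make $\eta$ vanish on $\fy$. The datum is then standard.
\end{proof}

\subsection{The two implications}

\para{Sufficiency}
Let $\xi\in A(\n,\eta)\cap\WF(\pi)$. We argue by induction on the least $k$ such that
$(\n,\eta)\in\cW_k$. The case $k=0$ is Proposition \ref{standard}. Otherwise, choose
a move whose successors lie in $\cW_{k-1}$. By Lemma \ref{moves} i), $\xi$ belongs to
some $A(\n',\eta_c)$. By induction $\pi$ is $(\n',\eta_c)$-distinguished, and we
conclude by Lemma \ref{moves} ii).

\para{Families of data}\label{families}
We refer to \cite{BCR} for semialgebraic geometry. The data of a given dimension
form a semialgebraic subset of the dual of the tautological bundle on a
Grassmannian. By the Tarski--Seidenberg theorem, the sets $\cW_k$ are
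semialgebraic. Recall that a surjective semialgebraic map has a semialgebraic
section, and that a semialgebraic map is Nash (that is, smooth and semialgebraic) on
the strata of a suitable finite Nash stratification.

A \emph{family} is a Nash map $y\mapsto(\n_y,\eta_y)$ from a Nash manifold $Y$ to the
data of some dimension. We say that it \emph{occurs} in $\pi$ if there is a non-zero
continuous linear form $\Lambda$ on $C_c^\infty(Y,\pi)$ which kills all functions
\begin{equation}\label{relations}
y\mapsto\big(\pi(Z_y)-i\eta_y(Z_y)\big)w(y),
\end{equation}
where $w\in C_c^\infty(Y,\pi)$ and $Z_y\in\n_y$ depends smoothly on $y$. When $Y$ is a
point, this means that $\pi$ is distinguished.

\begin{lem}
Suppose that a family over $Y$ occurs in $\pi$.
\begin{enumerate}
\item For any finite semialgebraic partition of $Y$, some part contains a Nash
submanifold over which the family occurs.
\item Let $X_y$ be a Nash family of moves, which are all expansions or all
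exchanges. Then the family of successors, parametrized by $Y\times\RR$, occurs.
\end{enumerate}
\end{lem}
\begin{proof}
i) The functions (\ref{relations}) span a $C^\infty(Y)$-module, so we may multiply
$\Lambda$ by smooth functions. Refine the partition into a Nash stratification. Let
$Y'$ be a stratum of maximal dimension among those which meet the support of
$\Lambda$. By the frontier condition, this support is contained in $Y'$ near any
point of $Y'$. After a cut-off, $\Lambda$ is non-zero, with compact support in $Y'$,
inside a coordinate chart adapted to $Y'$.

Now $\Lambda$ has finite order, so it is killed by a power of the ideal $I$ of $Y'$
in this chart. Multiplying by a suitable monomial in the transverse coordinates, we
may assume that $\Lambda\neq0$ and $I\Lambda=0$. Then $\Lambda$ factors through
restriction to $Y'$. Since smooth sections over $Y'$ extend locally, the family
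occurs over $Y'$.

ii) For $w\in C_c^\infty(Y\times\RR,\pi)$, put
$$w^\flat(y):=\int_\RR\pi(\exp tX_y)\Big(\int_\RR w(y,c)e^{-itc}dc\Big)dt.$$
The inner integral decreases rapidly in $t$. Since $X_y$ is nilpotent and $\pi$ has
moderate growth, $\pi(\exp tX_y)$ and its derivatives in $y$ grow polynomially in
$t$. So $w\mapsto w^\flat$ is a continuous map to $C_c^\infty(Y,\pi)$. Put
$\Lambda'(w)=\Lambda(w^\flat)$.

Integration by parts in $t$ shows that $\big((\pi(X_y)-ic)w\big)^\flat=0$. Next, let
$Z_y$ be a smooth section of $(\n_y)_{X_y}$. Then $\Ad(\exp tX_y)Z_y$ is a polynomial
in $t$ with coefficients in $\n_y$, on which $\eta_y$ takes the constant value
$\eta_y(Z_y)$. Hence $\big((\pi(Z_y)-i\eta_y(Z_y))w\big)^\flat$ is a finite sum of
functions (\ref{relations}). Thus $\Lambda'$ has the required equivariance.

Finally, take $w(y,c)=w_0(y)\chi(\varepsilon c)$, with $\chi\in C_c^\infty(\RR)$ and
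$\chi(0)=1$. Then $w^\flat\to2\pi w_0$ as $\varepsilon\to0$. So $\Lambda'\neq0$.
\end{proof}

\para{Necessity}
Call a family \emph{bad} if $A(\n_y,\eta_y)\cap\WF(\pi)=\emptyset$ for all $y$. We
prove by induction on $k$ that no bad family with values in $\cW_k$ occurs in $\pi$.
By Proposition \ref{reduction}, this will finish the proof of the main theorem.

Suppose first that a bad family of standard data occurs. There are finitely many
conjugacy classes of tuples $(\fv,\fl,e,h,f)$ as in Definition \ref{standard}. By
Lemma \ref{families} i), we may assume that there are one such tuple and a Nash map
$g:Y\to G$, such that $(\n_y,\eta_y)$ is attached to the conjugate of this tuple by
$g(y)$. Take $S$ as in (\ref{larget}). For $\chi\in C_c^\infty(Y)$, the functional
$$v\mapsto\Lambda\big(y\mapsto\chi(y)\,\pi(g(y))v\big)$$
is equivariant for $(\g^S_{\geq2},\la f,\cdot\ra)$. It is non-zero for some $\chi$,
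because $C_c^\infty(Y)\otimes\pi$ is dense in $C_c^\infty(Y,\pi)$. Proposition
\ref{necessary} gives $f\in\WF(\pi)$. But $\Ad(g(y))f\in A(\n_y,\eta_y)$, so the
family is not bad.

Suppose now that a bad family with values in $\cW_k$ occurs, where $k>0$. By Lemma
\ref{families} i) and the induction hypothesis, we may assume that it has a Nash
family of moves, of constant type, whose successors lie in $\cW_{k-1}$. The family of
successors occurs by Lemma \ref{families} ii). It is bad by Lemma \ref{moves} i),
since $\WF(\pi)$ is $G$-stable. This contradicts the induction hypothesis. \qed

\para{Proof of the corollary}
In i) we have $f\in A(\n,\eta)\subset f+\g^S_{>-2}$, and we apply (\ref{contract}).
To recover the conjecture of Gourevitch and Sahi, let $S$ take the value $2$ on every
simple restricted root. Then $\g^S_{\geq2}$ is the Lie algebra of a maximal unipotent
subgroup, and $\g^S_{-2}$ parametrizes its unitary characters.

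For ii), let $\m$ be a polarization at a point $\xi$ of the Kirillov orbit $\Omega$.
Realize $\tau$ by induction from $\exp\m$. Then $\tau^\infty$ is the Schwartz space of
$\exp\m\backslash N\simeq\RR^k$, and $U(\n)$ acts on it through the full Weyl algebra
\cite[Thm 4.1.1]{CG}. If $\lambda$ is equivariant for $(\m,\xi|_\m)$, the functions
$n\mapsto\lambda(\pi(n)v)$ have polynomial growth of a fixed order, and they form a
module over the Weyl algebra. So they are Schwartz functions, depending continuously
on $v$. Conversely, a non-zero $N$-map $\pi\to\tau^\infty$ gives a non-zero $\lambda$
by evaluation at $1$. Now the extensions of $\xi|_\m$ to $\n$ all lie in $\Omega$, and
the image of $\WF(\pi)$ in $\n^*$ is $N$-stable. So ii) follows from the theorem.

For iii), the set $\WF(\pi)$ contains a regular nilpotent element, by i). The regular
nilpotent elements form a single $\mathbf G_{\rm ad}(\RR)$-orbit, which is a finite
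union of $G$-orbits and is dense in the real nilpotent cone. So the conjugates of
$\WF(\pi)$ cover this cone. On the other hand, $\n$ lies in the nilradical of a Borel
subalgebra, which is dual to the opposite nilradical. Hence $A(\n,\eta)$ contains a
nilpotent element, and the theorem applies. \qed

\para{Remark on non-archimedean fields}
The main theorem does not extend to $p$-adic groups. Indeed, $0$ belongs to the wave
front set of a cuspidal representation, whereas its proper Jacquet modules vanish.
This accounts for the exceptional case in the conjecture of \cite{LP}. Over $\RR$,
Theorem \ref{jacquet} removes this obstruction.

\end{document}
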